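# Beyond polylogarithmic bounds for polynomial progressions of distinct degrees

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $m\ge2$, let $P_1,\dots,P_m\in\mathbb Z[y]$ have degrees $1\le d_1<\dots<d_m$, and put $P_0=0$. Let $r_P(N)$ be the largest size of a subset of $[N]=\{1,\dots,N\}$ containing no progression
$$x,\ x+P_1(y),\ \dots,\ x+P_m(y)$$
with distinct terms. Our upper bounds therefore also apply to sets avoiding all progressions with $y\ne0$. The family $P$ is *intersective* if the $P_j$ have a common root modulo every integer, for example if all $P_j(0)=0$. This is equivalent to $r_P(N)=o(N)$ [2, 3]. Throughout, constants may depend on $P$.

**Previous results.** When all $P_j(0)=0$, Peluse [13] proved $r_P(N)\ll N(\log\log N)^{-c}$. The best bound I know of is
$$r_P(N)\ll N(\log N)^{-c}\quad\text{for some }c>0,$$
due to Peluse and Prendiville [14] for $P=(y,y^2)$ and to Shao and Wang [15] in general. For $(y,y^2)$, a preprint of Zhao [16] states the bound $N\exp(-c(\log\log N)^\beta)$ for some $\beta>0$. Much stronger bounds are known for two-term patterns [6, 11] and for arithmetic progressions [8, 12].

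**New results.**

**Theorem 1.** *If $P$ is intersective, then $r_P(N)\ll_K N(\log N)^{-K}$ for every $K>0$.*

In particular, every set of positive integers with divergent reciprocal sum contains every such progression. For two classes we obtain quasipolynomial bounds.

**Theorem 2.** *There is $c>0$ such that $r_P(N)\ll N\exp(-(\log N)^c)$ in each of the following cases.*

*(a) $P_j=c_jh^{n_j}$, where $h\in\mathbb Z[y]$ is intersective, $c_j\in\mathbb Z\setminus\{0\}$ and $1\le n_1<\dots<n_m$. This includes $x,x+y,x+y^2,\dots,x+y^m$.*

*(b) $m=2$, $P_1(0)=P_2(0)=0$, and $P_1'(0),P_2'(0)$ are distinct and nonzero.*

A power saving is false in general.

**Theorem 3.** *Suppose that $\gcd(P_1,\dots,P_m)=y$ in $\mathbb Q[y]$ and that two of the numbers $P_j'(0)$ are distinct and nonzero. Then $r_P(N)\ge N\exp(-O(\sqrt{\log N}))$.*

So for $x,\ x+y,\ x+2y+y^2$, Theorem 2 is sharp apart from the value of $c$. I do not obtain a quasipolynomial bound for every family, and the constant in Theorem 1 is not explicit.

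The upper bounds come from a reduction to finitely many primes. For periodic functions on $\mathbb Z$, put
$$\Lambda^*(F_0,\dots,F_m)=\mathbb E_{x,y}\prod_{j=0}^mF_j(x+P_j(y)),$$
where $x,y$ run over a common period. Let $\sigma_q(\beta)$ be the infimum of $\Lambda^*(1_B,\dots,1_B)$ over sets $B$ of density at least $\beta$ that are periodic modulo a power of $q$.

**Theorem 4.** *There is $C=C(P)$ with the following property. Let $0<\alpha\le1/C$ and $0<\gamma\le\alpha^C$. Suppose that $\sigma_q(\alpha^C)\ge\gamma$ for all $2\le q\le\exp(\log^C(1/\alpha))$. Then $r_P(N)<\alpha N$ whenever $\log N\ge\log^C(1/\gamma)$.*

The earlier proofs replace $N$ by a small power of $N$ at each density increment. The proof of Theorem 4 avoids this loss. We first choose $q$ so that the set is well spread modulo integers coprime to $q$, and show that those moduli affect the count only by a bounded factor. Only afterwards do we choose the size of $y$.

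The main external input is the multilinear Weyl inequality of Kosz, Mirek, Peluse, Wan and Wright [9], which builds on [13]. Theorem 1 also uses the Bergelson–Leibman theorem, and Theorem 2(b) uses the Kelley–Meka theorem. Section 3 adapts Green and Sawhney's use [6] of hypercontractivity for global functions [7]. Pigeonholing over scales and the method of Lemma 11 go back to Bourgain [4]; see also Li [10].

**Notation.** We write $e(t)=e^{2\pi it}$ and $\hat f(\xi)=\sum_xf(x)e(-\xi x)$, and $\operatorname{den}\xi$ is the reduced denominator of $\xi\in\mathbb Q/\mathbb Z$. Norms of periodic functions are normalized. An *$H$-block* is a set $[iH,(i+1)H)\cap\mathbb Z$ with $i\in\mathbb Z$, and $\mathsf E_H$ denotes averaging over $H$-blocks. For functions supported in $[0,N)$, put
$$\Lambda_M(f_0,\dots,f_m)=\frac1N\sum_x\mathbb E_{y\in[M]}\prod_{j=0}^mf_j(x+P_j(y)).$$

## 2. Tools

Let $\mathfrak M_j$ be the set of $\theta\in\mathbb R/\mathbb Z$ within $RM^{-d_j}$ of a rational with denominator at most $R$.

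**Multilinear Weyl inequality [9].** *Let $1<p_i<\infty$ and $1/p=\sum_{i=1}^m1/p_i\le1$. There is $c>0$ such that the following holds for $1\le R\le M$ and $F_i\in\ell^{p_i}(\mathbb Z^m)$. Suppose that, for some $j$, $F_j\in\ell^2$ and its Fourier transform in the $j$th variable vanishes on $\mathfrak M_j$. Then*
$$\Big\|\mathbb E_{y\in[M]}\prod_{i=1}^mF_i(z+P_i(y)\mathbf e_i)\Big\|_{\ell^p(\mathbb Z^m)}\ll R^{-c}\prod_{i=1}^m\|F_i\|_{p_i}.$$

We use only $p_j=2$ and $p_i=2m$ for $i\ne j$. Fix $c\in(0,1]$ valid for all these choices.

**Lemma 5.** *Let $1\le j\le m$ and $R\ge1$.*

*(i) Let $b_1,\dots,b_m$ be nonzero integers and $F_0,\dots,F_m$ periodic functions. If every frequency $\xi$ of $F_j$ has $\operatorname{den}(b_j\xi)>R$, then, uniformly in the $b_i$,*
$$\Big|\mathbb E_{x,y}F_0(x)\prod_{i\ge1}F_i(x+b_iP_i(y))\Big|\ll R^{-c}\prod_{i\ge0}\|F_i\|_{2m}.$$

*(ii) Let $R\le M$ and $H\mid N$. Let $f_0,\dots,f_m$ be supported in $[0,N)$, with $\|f_j\|_2^2\le N$ and $|f_i|\le1$ for $i\ne j$. Suppose that $|\mathbb E_{x\in J}f_j(x)e(-\xi x)|\le\eta$ for all $H$-blocks $J$ and all $\xi$ with $\operatorname{den}\xi\le R$. Then*
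$$|\Lambda_M(f_0,\dots,f_m)|\ll R^{-c}+R\eta+R^2HM^{-d_j}.$$

*Proof.* We first show that, for finitely supported $f_i$ and $R\le M$,
$$\Big|\sum_x\mathbb E_{y\in[M]}f_0(x)\prod_{i\ge1}f_i(x+b_iP_i(y))\Big|\ll\Big(R^{-c}\|f_j\|_2+\|\hat f_j(\theta)1_{\mathfrak M_j}(b_j\theta)\|_{L^2}\Big)\prod_{i\ne j}\|f_i\|_{2m}.\tag{1}$$
Put $F_{i,x}(z)=f_i(x+b\cdot z)1_{[Z]^m}(z)$. The sum in (1) is the limit, as $Z\to\infty$, of
$$Z^{-m}\sum_{x,z}\mathbb E_yF_{0,x}(z)\prod_{i\ge1}F_{i,x}(z+P_i(y)\mathbf e_i).$$
Let $F'_{j,x}$ be the Fourier projection of $F_{j,x}$ to $\mathfrak M_j$ in the $j$th variable. Apply the Weyl inequality to $F_{j,x}-F'_{j,x}$ and Hölder's inequality to $F'_{j,x}$. Then apply Hölder's inequality in $x$. We have $Z^{-m}\sum_x\|F_{i,x}\|_s^s=\|f_i\|_s^s$ and
$$Z^{-m}\sum_x\|F'_{j,x}\|_2^2=\int|\hat f_j(\theta)|^2(\mathcal K_Z*1_{\mathfrak M_j})(b_j\theta)\,d\theta,$$
where $\mathcal K_Z$ is the Fejér kernel. Dominated convergence gives (1).

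For (i), take $M$ to be a multiple of the common period, so large that none of the points $b_j\xi$ lies in the closed set $\mathfrak M_j$. Apply (1) to $f_i=F_i1_{[X]}$. On $\{\theta:b_j\theta\in\mathfrak M_j\}$, the function $\hat f_j$ is bounded independently of $X$. Divide by $X$ and let $X\to\infty$.

For (ii), fix $\xi$ with $\operatorname{den}\xi\le R$ and put $g(x)=f_j(x)e(-\xi x)$. Then $\|\mathsf E_Hg\|_2\le\eta\sqrt N$. Taking partial sums, $g-\mathsf E_Hg=G(\cdot)-G(\cdot-1)$ with $\|G\|_2\le H\sqrt N$. So the $L^2$ norm of $\hat f_j$ on the arc about $\xi$ is $O((\eta+RHM^{-d_j})\sqrt N)$. Sum the squares over the at most $R^2$ arcs and use (1). ∎

**Lemma 6.** *Let $B$ have measure $\beta>0$ in a probability space. Let $u_i$ be the conditional expectations of $1_B$ along a nested sequence of finite partitions. Then $\sum_i\|u_{i+1}-u_i\|_1^2\le2\beta^2\log(1/\beta)$.*

*Proof.* Order the partitions from coarse to fine. The numbers $\beta^{-1}\int u_i\log u_i$ lie in $[\log\beta,0]$. Their successive differences are the relative entropies of $u_{i+1}/\beta$ with respect to $u_i/\beta$. Apply Pinsker's inequality. ∎

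## 3. Spread measures

Write $u\parallel r$ if $u\mid r$ and $(u,r/u)=1$.

**Lemma 7.** *Let $\mathcal X$ be a finite set of positive integers, each with at most $n$ prime factors counted with multiplicity. For $r\in\mathcal X$, let $F_r$ be a linear combination of the $e(\xi x)$ with $\operatorname{den}\xi=r$. Suppose that, for all $u$ and $x$,*
$$\sum_{r\in\mathcal X,\ u\parallel r}\mathbb E\big(|F_r|^2\mid x\bmod u\big)\le V^2.$$
*Then $\|\sum_rF_r\|_{2k}\le(10k)^nV$ for every integer $k\ge1$.*

*Proof.* By the Chinese remainder theorem, $x$ has independent coordinates $x_p$. Let $G_T$ be the sum of the $F_r$ for which $r$ has set of prime divisors $T$. At most $2^n$ integers with at most $n$ prime factors have a given set of prime divisors. So Cauchy–Schwarz gives, for every set $S$ of primes,
$$\sum_{T\supseteq S}\mathbb E(|G_T|^2\mid x_S)\le4^nV^2.$$
Let $x'$ be an independent copy of $x$, and put $\tilde G_T=\sum_{U\subseteq T}(-1)^{|U|}G_T(x'_U,x_{T\setminus U})$. Since $G_T$ has mean zero in each $x_p$ with $p\in T$, we have $G_T=\mathbb E_{x'}\tilde G_T$. Applying Cauchy–Schwarz and grouping the sets $U$ by $U\cap S$ gives
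$$\sum_{T\supseteq S}\mathbb E(|\tilde G_T|^2\mid x_S,x_S')\le16^nV^2.\tag{2}$$

Swapping $x_p$ and $x'_p$ changes the sign of $\tilde G_T$ if $p\in T$, and otherwise fixes it. Make these swaps at random. Bonami's inequality says that a polynomial of degree at most $n$ in random signs has $L^{2k}$ norm at most $(2k)^{n/2}$ times its $L^2$ norm. Together with Jensen's inequality, it gives
$$\Big\|\sum_TG_T\Big\|_{2k}\le(2k)^{n/2}(\mathbb E\,\Sigma^k)^{1/2k},\qquad\Sigma=\sum_T|\tilde G_T|^2.$$
Expand $k-1$ of the factors $\Sigma$. Each resulting term depends on a set $S_0$ of at most $kn$ primes, and $S_0$ has at most $(ek)^n$ subsets of size at most $n$. Grouping $T$ by $T\cap S_0$, (2) gives $\mathbb E(\Sigma\mid x_{S_0},x'_{S_0})\le(16ek)^nV^2$. Iterating, $\mathbb E\,\Sigma^k\le((16ek)^nV^2)^k$. Finally, $32e<100$. ∎

Put $\varepsilon=c/(8m(m+1))$. Let $K$ be large in terms of $P$, and set
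$$k=\lceil\log K\rceil,\qquad w=(20k)^{1/\varepsilon}.$$
Let $q$ be divisible by all primes up to $w$, and let $Q\ge1$. A probability measure $\nu$ on $\mathbb Z$ is *spread* if:

- **(S1)** it is supported on a progression $U$ whose common difference is a power of $q$, with $|U|\ge Q^{4k}$ and $\nu(x)\le K/|U|$;
- **(S2)** $\nu(b+r\mathbb Z)\le r^{\varepsilon-1}$ for all $b$ and all $r\le Q$ coprime to $q$.

Let $\nu^{[R]}(x)=\sum\hat\nu(\xi)e(\xi x)$, summed over all $\xi$ whose denominator is at most $R$ and coprime to $q$. This function is real.

**Proposition 8.** *If $\nu_0,\dots,\nu_m$ are spread and $1\le Q_j\le Q$, then $\Lambda^*(\nu_0^{[Q_0]},\dots,\nu_m^{[Q_m]})\ge1/2$.*

*Proof.* All moduli in this proof are coprime to $q$. We first show that, for $\nu$ spread, $1\le R\le Q$, and any set $\mathcal X\subseteq[1,R]$ of moduli,
$$\Big\|\sum_{\operatorname{den}\xi\in\mathcal X}\hat\nu(\xi)e(\xi x)\Big\|_{2k}\le3R^{4\varepsilon}.\tag{3}$$
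Moduli up to $R$ have at most $n=\lfloor\log R/\log w\rfloor$ prime factors, and $(20k)^n\le R^\varepsilon$. For $s\le R$, put $\nu_{s,b}=s1_{b+s\mathbb Z}\,\nu$ and $\mathcal X_s=\{r\le R/s:(r,qs)=1\}$. Define
$$V^2=\max_{s\le R,\ b}\ \sum_{\operatorname{den}\xi\in\mathcal X_s}|\hat\nu_{s,b}(\xi)|^2.$$

Fix any $s,b$ and let $F_r(x)=\sum_{\operatorname{den}\xi=r}\hat\nu_{s,b}(\xi)e(\xi x)$. If $r=ut\in\mathcal X_s$ with $(u,t)=1$, the formula for Ramanujan sums gives
$$F_r(x)=\sum_{v\mid u}\mu(u/v)\sum_{\operatorname{den}\zeta=t}\hat\nu_{sv,b_v}(\zeta)e(\zeta x),$$
where $b_v\equiv b\pmod s$ and $b_v\equiv x\pmod v$. Here $t\in\mathcal X_{sv}$, and $u$ has at most $2^n$ divisors. By Parseval and Minkowski, the hypothesis of Lemma 7 holds with $2^nV$ in place of $V$. Hence
$$\Big\|\sum_{r\in\mathcal X}F_r\Big\|_{2k}\le R^\varepsilon V\qquad(\mathcal X\subseteq\mathcal X_s).\tag{4}$$

Now let $s,b$ attain the maximum, and put $G=\sum_{r\in\mathcal X_s}F_r$. The Fourier coefficients of $G$ have $\ell^1$ norm at most $RV$. Every nontrivial character occurring in $G^{2k}$ has denominator at most $R^{2k}$ and coprime to $q$, so its mean on $U$ is at most $R^{2k}/|U|$ in modulus. By (S1) and (4), $\mathbb E_UG^{2k}\le2(R^\varepsilon V)^{2k}$. The measure $\nu_{s,b}$ has mass at most $R^\varepsilon$ and is pointwise at most $RK/|U|$. Hölder's inequality gives
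$$V^2=\sum_xG(x)\nu_{s,b}(x)\le R^\varepsilon(2RK)^{1/2k}R^\varepsilon V\le3R^{3\varepsilon}V.$$
So (3) follows from (4) with $s=1$.

Split each $\nu_j^{[Q_j]}$ into pieces with denominators in $(2^{i_j-1},2^{i_j}]$, $i_j\ge0$, and expand $\Lambda^*$. The term with all $i_j=0$ equals $1$. Consider any other nonzero term, and let $i=\max_ji_j$. Then $2^i>w$. Only frequencies summing to zero contribute, so $i_0\le i_1+\dots+i_m$. Hence $i_j\ge i/m$ for some $j\ge1$. By Lemma 5(i) and (3), the term is
$$\ll2^{-ci/m+4\varepsilon(m+1)i}=2^{-ci/2m}.$$
These terms contribute $O(\sum_{2^i>w}(i+1)^{m+1}2^{-ci/2m})$, which is at most $1/2$ for large $K$. ∎

## 4. Proof of Theorem 4

After halving $\alpha$ and enlarging $C$, we may assume that $N$ is a power of $2$. Let $A\subseteq[0,N)$ have $|A|\ge\alpha N$. Put $K=4/\alpha$, take $k,w$ as in Section 3, and define
$$W=\prod_{p\le w}p,\qquad\rho_*=K^{2/\varepsilon},\qquad\delta=\gamma^{2m+5},$$
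$$Q_j=\big\lceil(Q_1\cdots Q_{j-1}/\delta)^{3/c}\big\rceil\quad(1\le j\le m),\qquad Q=Q_0=Q_1\cdots Q_m,$$
$$T=\lceil\log_2Q\rceil,\qquad Y=(W\rho_*Q)^T.$$
Let $H$ be the least power of $2$ exceeding $Y^{5k}$. Then $K^{m+1}\le1/\delta\le Y$. Also $\log(W\rho_*)\le\log^{O(1)}(1/\alpha)$ and $\log H\le\log^{O(1)}(1/\gamma)$, with exponents independent of $C$.

### Step 1: choosing the modulus

A *cell of modulus $D$* is the intersection $U$ of an $H$-block in $[0,N)$ with a residue class modulo $D$. Its *density* is $|A\cap U|D/H$. This is at most $2$ when $D\le H$.

Call a positive integer $\rho\le\rho_*Q$ *admissible* if the cells of modulus $(W\rho)^T$ and density at least $\frac12\alpha\rho^{\varepsilon/2}$ together contain at least $\frac12\alpha\rho^{-3}N$ elements of $A$. The integer $1$ is admissible, and every admissible integer is at most $\rho_*$.

Let $\rho$ be the largest admissible integer, and put $q=W\rho$ and $D=q^T$. Call the cells in the definition *dense*. Call a dense cell $U$ *good* if the uniform measure $\nu_U$ on $A\cap U$ satisfies (S2). It satisfies (S1) automatically.

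We claim that the good cells contain at least $\frac14\alpha\rho^{-3}N$ elements of $A$. Suppose not. Assign to each dense cell that is not good a residue class violating (S2); its modulus $r$ lies in $(w,Q]$. Since $\sum_{r>w}r^{-2}\le1/4$, for some $r$ the cells assigned modulus $r$ contain at least $\alpha\rho^{-3}r^{-2}N$ elements of $A$.

The violating classes cut out cells of modulus $Dr$. These contain at least $\alpha(\rho r)^{-3}N$ elements of $A$, and each has density at least
$$\tfrac12\alpha\rho^{\varepsilon/2}r^\varepsilon\ge\alpha(\rho r)^{\varepsilon/2}.$$
Split them into cells of modulus $(qr)^T$. Those with less than half the density of their parent hold at most half of these elements. So $\rho r$ is admissible, a contradiction.

Thus a proportion at least $\frac18\alpha\rho_*^{-3}\ge2\alpha^C$ of the cells of modulus $D$ are good. For $a,b\in\mathbb Z/D\mathbb Z$, let $E_a$ be the union of the $H$-blocks $I$ for which $I\cap(a+D\mathbb Z)$ is good, and let
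$$E_{a,b}=\bigcap_{j=0}^mE_{a+P_j(b)}.$$
In a proportion at least $\alpha^C$ of the blocks, the good residues have density at least $\alpha^C$. Applying the hypothesis on $\sigma_q$ in each such block gives $\mathbb E_{a,b}|E_{a,b}|\ge\gamma^2N$. Hence $|E_{a,b}|\ge\gamma^2N/2$ for a proportion at least $\gamma^2/2$ of the pairs $(a,b)$.

### Step 2: choosing the size of $y$

For $M=H^\ell$, put $H_0=H$ and $H_j=M^{d_j}/H$ for $j\ge1$. We claim that there is $\ell$ with $4\le\ell\ll\log(1/\gamma)$ such that
$$\mathbb E_{a,b}\,\Lambda_M\big(1_{E_a},\mathsf E_{H_1}1_{E_{a+P_1(b)}},\dots,\mathsf E_{H_m}1_{E_{a+P_m(b)}}\big)\ge\delta.\tag{5}$$
For large $C$, the hypothesis on $N$ ensures that all block lengths used below divide $N$.

Fix $E=E_{a,b}$ with $\beta=|E|/N\ge\gamma^2/2$. Put $u_i=\mathsf E_{H^i}1_E$ and $\tau=1/(8m)$. In this step, norms and inner products are normalized by $N$. By Lemma 6, some positive multiple $\ell\ll\log(1/\gamma)$ of $4$ satisfies
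$$\|u_{\ell d_j-2}-u_{\ell d_j+1}\|_1\le\tau\beta\qquad(1\le j\le m).$$

Fix $j$, write $i=\ell d_j$, and let $Z=\{x\in\mathbb Z:u_{i-1}(x)<\tau\beta\}$. This is a union of $H^{i-1}$-blocks, and $\langle1_E,1_Z\rangle\le\tau\beta$. For any integer $t$, the function $1_{Z-t}$ is constant on all but a proportion $O(1/H)$ of the $H^{i-2}$-blocks in $[0,N)$. Therefore
$$|\langle1_E-u_{i+1},1_{Z-t}\rangle|\le\tau\beta+O(1/H).$$
If $t=P_j(y)$ with $y\in[M]$, then $t=O(H^i)$, so $\|u_{i+1}(\cdot-t)-u_{i+1}\|_1\ll1/H$. Comparing this $t$ with $t=0$ gives
$$\langle1_E,1_{Z-t}\rangle\le3\tau\beta+O(1/H)\le\beta/(2m).$$

So for every $y\in[M]$, at least half of the $x\in E$ satisfy $\mathsf E_{H_j}1_E(x+P_j(y))\ge\tau\beta$ for all $j\ge1$. Since $E\subseteq E_{a+P_j(b)}$, the term $(a,b)$ in (5) is $\gg\gamma^{2m+2}$. Pigeonholing on $\ell$ makes the average $\gg\gamma^{2m+4}/\log(1/\gamma)$. This proves (5).

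### Step 3: counting

Let $f=(H/D)\sum_{U\text{ good}}\nu_U$. Then $0\le f\le K1_A$, and $f$ has mean at most $1$ on each $H$-block.

For $0\le j\le m$, let $\Xi_j$ consist of all $a/D+\zeta\in\mathbb Q/\mathbb Z$ with $\operatorname{den}\zeta\le Q_j$ coprime to $q$. It has at most $Y$ elements, all with denominator at most $Y$. Since $2^T\ge Q$, it contains every rational with denominator at most $Q_j$. For an $H_j$-block $J$, put
$$\hat f_J(\xi)=\mathbb E_{x\in J}f(x)e(-\xi x),\qquad\Phi_{j,J}(x)=\sum_{\xi\in\Xi_j}\hat f_J(\xi)e(\xi x).$$
Note that $|\hat f_J|\le1$. By orthogonality modulo $D$, for $x\equiv a\pmod D$ we have
$$\Phi_{j,J}(x)=\mathbb E_{I\subseteq J}\,1_{I\subseteq E_a}\,\nu_{I\cap(a+D\mathbb Z)}^{[Q_j]}(x),\tag{6}$$
where $I$ runs over $H$-blocks.

For $j\ge1$, define $f_j=\Phi_{j,J}$ on each $J$. By (6), $f_j$ is real and $|f_j|\le Q_j^2$. The elements of $\Xi_j$ are $Y^{-2}$-separated, so
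$$|\mathbb E_{x\in J}(f-f_j)(x)e(-\xi x)|\le Y^3/H\qquad(\xi\in\Xi_j).$$
Consequently $|\mathbb E_J(f-f_j)f_j|\le1$, and so $\mathbb E_J(f-f_j)^2\le K+2$.

Replace $f$ by $f_j$ in position $j$ of $\Lambda_M(f,\dots,f)$, successively for $j=1,\dots,m$. By Lemma 5(ii), with $R=Q_j$ and block length $H_j$, the $j$th replacement costs
$$\ll K^{m+1}(Q_1\cdots Q_{j-1})^2\big(Q_j^{-c}+Y^4/H\big)\ll\delta^2.$$

To estimate $\Lambda_M(f,f_1,\dots,f_m)$, split $[0,N)\times[M]$ into squares $I\times I'$ of side $H$. On a square, $x+P_j(y)$ varies by $O(HM^{d_j-1})=O(H_j/H^2)$ for $j\ge1$. So on all but a proportion $O(H^{-2})$ of the squares, each $x+P_j(y)$ stays in a single $H_j$-block $J_j$. The exceptional squares contribute $O(\delta^2)$. On any other square, the average of $f(x)\prod_{j\ge1}f_j(x+P_j(y))$ equals
$$\sum_{\xi_1\in\Xi_1,\dots,\xi_m\in\Xi_m}\hat f_I\Big(-\sum_j\xi_j\Big)\prod_j\hat f_{J_j}(\xi_j)\ \mathbb E_{y\in I'}\,e\Big(\sum_j\xi_jP_j(y)\Big).$$
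Here $-\sum_j\xi_j\in\Xi_0$, and the exponential has period at most $DQ\le Y$. Completing the average in $y$, this expression is
$$\Lambda^*(\Phi_{0,I},\Phi_{1,J_1},\dots,\Phi_{m,J_m})+O(Y^{m+1}/H).$$

Residues modulo $D$ are independent of residues modulo integers coprime to $q$. So (6) and Proposition 8 bound this main term below by
$$\tfrac12\,\mathbb E_{a,b}\,1_{I\subseteq E_a}\prod_{j=1}^m\frac{|J_j\cap E_{a+P_j(b)}|}{|J_j|}.$$
This is half the value on the square of the integrand in (5). Averaging over squares, we obtain
$$\Lambda_M(f,\dots,f)\ge\delta/2-O(\delta^2).$$
The $O(1)$ values of $y$ for which two terms coincide contribute $O(K^{m+1}/M)=O(\delta^2)$. Hence $A$ contains a progression with distinct terms. ∎

## 5. Proofs of Theorems 1 and 2(a)

To bound $\sigma_q$, we may assume that $q$ is squarefree. We regard $B$ as an open and closed subset of $\mathbb Z_q=\prod_{p\mid q}\mathbb Z_p$, and let $\beta$ be its measure. All functions are locally constant.

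We work one prime at a time, as follows. Let $V=\prod V_p$ be an open subgroup and $u$ the average of $1_B$ over its cosets. Then $1_B-u$ is a telescoping sum, over $p\mid q$, of $1$-bounded functions, the $p$th having mean zero on cosets of $V_p$. Suppose a progression is sampled from a product measure. Freezing the other coordinates, the cost of replacing $1_B$ by $u$ in one position is at most a sum of $p$-adic estimates.

We also need Varnavides's averaging argument.

**Lemma 9.** *Let $S\subseteq\mathbb Z/n\mathbb Z$ have density at least $\tau$, and choose $x,s\in\mathbb Z/n\mathbb Z$ uniformly.*

*(i) Let $R_1,\dots,R_m\in\mathbb Z[t]$ have degree at most $d_m$ and vanish at $0$. Then $x,x+R_1(s),\dots,x+R_m(s)$ all lie in $S$ with probability $\gg_\tau1$, uniformly in $n$ and the $R_j$.*

*(ii) For fixed distinct nonzero integers $v,v'$, the points $x,x+vs,x+v's$ all lie in $S$ with probability $\gg\exp(-\log^{O(1)}(2/\tau))$.*

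*Proof.* (i) By the multidimensional Bergelson–Leibman theorem [2], there is $n_0$ such that every subset of $[n_0]^{md_m}$ of density at least $\tau/2$ contains points $z$ and $z+\sum_{i=1}^{d_m}t^i\mathbf e_{ji}$ $(1\le j\le m)$ with $0<|t|\le n_0$.

Write $R_j(t)=\sum_ia_{ji}t^i$, and pull $S$ back under $z\mapsto x+\sum_{j,i}a_{ji}s^iz_{ji}$. With probability at least $\tau/2$, the preimage has density at least $\tau/2$. So a single pair $(z,t)$ works with probability $\gg\tau n_0^{-O(1)}$. It gives a progression in $S$ with parameters $(x+\sum a_{ji}s^iz_{ji},\,st)$. Each such pair of parameters arises from at most $n_0$ pairs $(x,s)$.

(ii) We use the Kelley–Meka theorem for a general invariant equation in three variables ([8, 5]; it is also a special case of [12]). It says that, for some $n_0\ll\exp(\log^{O(1)}(2/\tau))$, every subset of $[n_0]$ of density at least $\tau/2$ contains $z,z+vt,z+v't$ with $t\ne0$. Repeat the argument with the map $z\mapsto x+zs$. ∎

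### Proof of Theorem 1

By compactness, the $P_j$ have a common root $z\in\mathbb Z_q$. Let $u_k$ be the average of $1_B$ over cosets of $q^k\mathbb Z_q$. For $x_0\in\mathbb Z_q$ and $k\ge1$, put
$$\mathcal L(g)=\mathbb E_{x\in x_0+q^k\mathbb Z_q}\,\mathbb E_{y\in z+q^k\mathbb Z_q}\prod_{j=0}^mg(x+P_j(y)).$$
We claim that, for some integer $\lambda=\lambda(P)\ge2$,
$$\mathcal L(1_B)=\mathcal L(u_{\lambda k})+O(2^{-k}).\tag{7}$$

Consider the corresponding $p$-adic average of $1$-bounded functions $f_i$, where some $f_j$ with $j\ge1$ has mean zero on cosets of $p^{\lambda k}\mathbb Z_p$. View the $f_i$ as periodic functions on $\mathbb Z$. At the cost of a factor $p^{2k}$, insert the conditions on $x$ and $y$ as indicator functions. Absorb the first into $f_0$. Expand the second as an average of unimodular multiples of $e(\theta y)$ with $\theta\in p^{-k}\mathbb Z$.

For this estimate we may assume that $P_1=a_1y+a_0$ is linear: otherwise adjoin the polynomial $y$, with the constant function $1$. Then $e(\theta y)$ is a constant times $e(-\theta x/a_1)\,e(\theta(x+P_1(y))/a_1)$, and can be absorbed into $f_0$ and $f_1$. The frequencies of $f_j$ still have denominators exceeding $p^{(\lambda-1)k}/|a_1|$. For large $\lambda$, Lemma 5(i) therefore bounds the average by $O(p^{-2k})$.

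Summing over $p$, we may replace $1_B$ by $u_{\lambda k}$ in positions $1,\dots,m$ at a cost of $O(2^{-k})$. The replacement in position $0$ is then exact. This proves (7).

Fix $L\ge2$ and let $k_0=\lceil C_L\log(2/\beta)\rceil$, with $C_L$ large. The numbers $\mu_k=\max u_k$ lie in $[\beta,1]$. So some $k=k_0\lambda^i$ with $0\le i\le\log(1/\beta)/\log L$ satisfies $\mu_{\lambda k}\le L\mu_k$. Choose $x_0$ with $u_k(x_0)=\mu_k$. Then
$$S=\{t\in\mathbb Z_q:u_{\lambda k}(x_0+q^kt)\ge\mu_k/2\}$$
has measure at least $1/(2L)$.

The polynomials $R_j(t)=q^{-k}P_j(z+q^kt)$ lie in $\mathbb Z_q[t]$ and vanish at $0$. Lemma 9(i), applied modulo $q^{(\lambda-1)k}$, gives $\mathcal L(u_{\lambda k})\gg_L\beta^{m+1}$. For large $C_L$, (7) now gives $\mathcal L(1_B)\ge2^{-k}$. Hence $\Lambda^*(1_B,\dots,1_B)\ge q^{-3k}$.

Since $k\le k_0\beta^{-\log\lambda/\log L}$ and $L$ is arbitrary,
$$\log(1/\sigma_q(\beta))\ll_\eta\beta^{-\eta}\log q\qquad\text{for every }\eta>0.$$
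Theorem 4 therefore applies with $\log(1/\gamma)\ll_\eta\alpha^{-2C\eta}$. For small $\alpha$, it follows that $r_P(N)\ge\alpha N$ forces $\log N\ll_\eta\alpha^{-2C^2\eta}$. As $C$ does not depend on $\eta$, Theorem 1 follows. ∎

### Proof of Theorem 2(a)

By Theorem 4, both parts of Theorem 2 follow from a bound
$$\log(1/\sigma_q(\beta))\ll\log^{O(1)}(2/\beta)\,\log q,\tag{8}$$
since we can then take $\log(1/\gamma)=\log^{O(1)}(1/\alpha)$.

Choose a root $z_p\in\mathbb Z_p$ of $h$, of multiplicity $e_p$. Write $h(z_p+u)=u^{e_p}(a_p+g_p(u))$ with $g_p\in u\mathbb Z_p[u]$. The nonzero number $a_p=h^{(e_p)}(z_p)/e_p!$ is a root of one of finitely many fixed integer polynomials, so its valuation is $O(1)$. For all $k$ above a constant independent of $p$, the binomial series shows that
$$u\mapsto u(1+g_p(u)/a_p)^{1/e_p}$$
is an isometry of $p^k\mathbb Z_p$ onto itself. So for $y$ uniform in $z_p+p^k\mathbb Z_p$, the vector $(P_j(y))_j$ is distributed as
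$$(b_{j,k,p}\,t^{e_pn_j})_j,\qquad b_{j,k,p}=c_j(a_pp^{ke_p})^{n_j},$$
with $t$ uniform in $\mathbb Z_p$.

Let $V_{j,k}=\prod_pb_{j,k,p}\mathbb Z_p$, and let $u_{j,k}$ be the average of $1_B$ over its cosets. Note that $V_{j,k+\ell}\subseteq q^\ell V_{j,k}$. Apply Lemma 5(i) to the finitely many families $(t^{en_j})_j$ with $e\le\deg h$, approximating the $b_{j,k,p}$ by integers. In the progression count over $x\in\mathbb Z_q$ and $y\in z+q^k\mathbb Z_q$, replacing $1_B$ by $u_{j,k+\ell}$ in each position $j\ge1$ then costs
$$\ll\sum_pp^{-c'\ell}\ll2^{-c'\ell}$$
for some $c'>0$ and all large $\ell$. Take $\ell=\lceil C'\log(2/\beta)\rceil$ with $C'$ large.

Let $\tau=1/(6m)$. By Lemma 6, some positive multiple $k\ll\ell\log(2/\beta)$ of $\ell$ satisfies $\|u_{j,k+\ell}-u_{j,k}\|_1\le\tau\beta$ for all $j$. Put $Z_j=\{u_{j,k+\ell}<\tau\beta\}$. For $t\in V_{j,k}$,
$$\langle1_B,1_{Z_j-t}\rangle=\langle u_{j,k+\ell},1_{Z_j-t}\rangle\le\langle u_{j,k},1_{Z_j}\rangle+\tau\beta\le3\tau\beta.$$
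Since $P_j(y)\in V_{j,k}$, the modified count is at least $\frac12\beta(\tau\beta)^m$, which dominates the error. Thus $\Lambda^*(1_B,\dots,1_B)\gg q^{-k}\beta^{m+1}$, proving (8). ∎

## 6. Proof of Theorem 2(b)

Let $\Gamma=P_2\circ P_1^{-1}\in\mathbb Q[[t]]$ and $a=\Gamma'(0)\notin\{0,1\}$. Near $y=0$, the progression is $x,\ x+t,\ x+\Gamma(t)$. Put
$$\Theta=\frac{\Gamma''}{\Gamma'(1-\Gamma')}.$$
As a function of $y$, this equals $R'/(RP_1')$, where $R=P_2'/(P_1'-P_2')$ is nonconstant. It is thus a nonzero rational function vanishing at infinity, so it is not constant. Let $\lambda=\Theta(0)$, and define $n\ge3$ by requiring that $\Theta-\lambda$ vanish to order exactly $n-2$. Set
$$\Gamma_0(t)=\lambda^{-1}\log(1-a+ae^{\lambda t}),\qquad\phi(x)=\lambda^{-1}(e^{\lambda x}-1),$$
interpreted as $at$ and $x$ if $\lambda=0$. The logarithmic derivatives of $\Gamma'/(1-\Gamma')$ and $\Gamma_0'/(1-\Gamma_0')$ are $\Theta$ and $\lambda$. This gives the first identity below, and the second is immediate:
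$$\Gamma(t)=\Gamma_0(t)+O(t^n),\qquad\phi(x+\Gamma_0(t))=(1-a)\phi(x)+a\phi(x+t).\tag{9}$$
So at resolution $|t|^n$ the pattern is linear after a change of coordinates. Lemma 11 will show that finer structure is irrelevant.

To make estimates uniform in $p$, call $F\in\mathbb Q[[X_1,\dots,X_s]]$ *tame* if, for some integer $C_F$, we have $p^{C_F}F(p^{C_F}X)\in\mathbb Z_p[[X]]$ for every prime $p$. Polynomials, $e^X$ and $\log(1+X)$ are tame. Rescaling to integral series shows that tameness is preserved by ring operations, differentiation, integration, composition, reciprocals, division by monomials and the implicit function theorem, whenever these are formally defined. In particular, $\Gamma,\Gamma_0,\Theta,\phi$ are tame.

Call a tame series with constant term $1$ a *unit*. If $F\ne0$ is tame in one variable, then $F(t(1+w))/F(t)$ is a unit in $(t,w)$. Absolute values of $p$-adic numbers below are $p$-adic.

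**Lemma 10.** *Let $F$ be a unit. If $\kappa$ is large, independently of $p$, then $|F|=1$ on $(p^\kappa\mathbb Z_p)^s$. Moreover, the formal integral of $F$ in any of its variables, between endpoints $u_i,u_i'\in p^\kappa\mathbb Z_p$, has absolute value $\prod|u_i-u_i'|$.*

*Proof.* We have $\int_u^{u'}X^i\,dX=(u'-u)(u^i+\dots+u'^i)/(i+1)$ and $|1/(i+1)|\le p^i$. So the constant term strictly dominates all the others. ∎

A *similarity* of ratio $\Delta$ multiplies all distances by $\Delta$. It carries uniform measure on a ball of radius $r$ to uniform measure on a ball of radius $\Delta r$. So the standard character $\psi$ of $\mathbb Q_p$, composed with it, has mean zero if $\Delta r>1$.

Fix a large $\kappa$. Write $\lesssim$ and $\approx$ for bounds up to factors $p^{O(1)}$.

**Lemma 11.** *Let $0\ne t_0\in p^\kappa\mathbb Z_p$, $\rho=|t_0|$ and $\mathcal B=t_0(1+p^\kappa\mathbb Z_p)$. Let $f_0,f_1,f_2$ be $1$-bounded on $\mathbb Z_p$, with $\hat f_2$ supported on $|\eta|=\Omega>1$. Then*
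$$\Big|\int\mathbb E_{t\in\mathcal B}\,f_0(x)f_1(x+t)f_2(x+\Gamma(t))\,dx\Big|\lesssim(\Omega\rho^n)^{-1/6}.$$

*Proof.* We may assume that $\Omega\rho^n$ exceeds a large fixed power of $p$. Partition $\mathbb Z_p$ into balls of radius $\max(1,|a|)\rho$. Both shifts preserve these balls, and restricting $f_2$ to one of them preserves its Fourier support condition. So it suffices to assume $\|f_1\|_2^2,\|f_2\|_2^2\lesssim\rho$ and to prove that $G(x)=\mathbb E_tf_1(x+t)f_2(x+\Gamma(t))$ satisfies
$$\|G\|_2^2\lesssim\rho(\Omega\rho^n)^{-1/3}.\tag{10}$$

Put $K(\xi,\eta)=1_{|\eta|=\Omega}\,\mathbb E_t\psi(\xi t+\eta\Gamma(t))$ and $K_h(\xi,\eta)=K(\xi,\eta)\overline{K(\xi+h,\eta-h)}$. By Plancherel on $\mathbb Q_p$,
$$\|G\|_2^2=\iiint\hat f_1(\xi)\overline{\hat f_1(\xi+h)}\,\hat f_2(\eta)\overline{\hat f_2(\eta-h)}\,K_h(\xi,\eta)\,d\xi\,d\eta\,dh.\tag{11}$$

*Evaluating $K$.* Let $r=p^{-\kappa}\rho$ be the radius of $\mathcal B$, and put $X=\Omega|\Gamma''(t_0)|r<\Omega$. Since $|\Gamma''(t_0)|\gtrsim\rho^{n-2}$, we have $Xr>1$. By Lemma 10, $\Gamma'$ is a similarity of ratio $|\Gamma''(t_0)|$ on $\mathcal B$. For $t\in\mathcal B$ and $|s|\le r$, we can write
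$$\Gamma(t+s)-\Gamma(t)-s\Gamma'(t)=\tfrac12\Gamma''(t_0)\tilde s^{\,2},$$
where $\tilde s/s$ is a unit in $(t_0,\ t/t_0-1,\ s/t_0)$. In particular, $s\mapsto\tilde s$ is an isometry.

If $|\xi+\eta\Gamma'(t_0)|>X$, the phase is a similarity of ratio at least $pX$ on each ball of radius $r/p$, so $K=0$. Otherwise there is a unique $t\in\mathcal B$ with $\xi+\eta\Gamma'(t)=0$, and
$$K(\xi,\eta)=g(\eta)\psi(\Phi(\xi,\eta)),\qquad\Phi=\xi t+\eta\Gamma(t).$$
Here $g(\eta)=\mathbb E_{|s|\le r}\psi(\frac12\eta\Gamma''(t_0)s^2)$ is a Gauss integral, of modulus $\lesssim(X\rho)^{-1/2}$.

*The norm of $K_h$.* The support of $K_h$ is a union of products of balls of radius $X_1=X/\max(1,|a|)$, and each ball occurs in $\lesssim1$ products. The support is empty unless $|h|\le X/|1-a|$. On one product, choose a value $\eta_0$ of $\eta$ and write
$$Y=\eta_0t_0\Gamma''(t_0),\quad\xi=-\eta_0\Gamma'(t_0)+Yu,\quad\eta=\eta_0+Yv,\quad t=t_0(1+w).$$
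Then $u,v,h/Y\in p^{\kappa-O_a(1)}\mathbb Z_p$. The critical point equation becomes
$$u+v\Gamma'(t)+\frac{\Gamma'(t)-\Gamma'(t_0)}{t_0\Gamma''(t_0)}=0.$$
Its left side is tame, with linear part $u+av+w$. So $w$ is a tame series in $(t_0,u,v)$ without constant term. Implicit differentiation gives $\Phi_{\xi\eta}=-\Gamma'(t)/(\eta\Gamma''(t))$, and then
$$(\partial_\xi-\partial_\eta)\Phi_{\xi\eta}=-\frac{\Theta'(t)\,\Gamma'(t)^2(1-\Gamma'(t))^2}{\eta^2\,\Gamma''(t)^3}.$$
This is a unit in $(t_0,u,v)$ times its value at $u=v=0$. That value has absolute value $\theta\approx\Omega\rho^nX^{-3}$.

Let $\Phi_h(\xi,\eta)=\Phi(\xi,\eta)-\Phi(\xi+h,\eta-h)$. By Lemma 10, applied to a triple integral, the map
$$\eta\mapsto\Phi_h(\xi,\eta)-\Phi_h(\xi',\eta)$$
is a similarity of ratio $\theta|h||\xi-\xi'|$. Let $\mathcal T$ be the operator with kernel $\psi(\Phi_h)$ on our product. The kernel of $\mathcal T\mathcal T^*$ is bounded by $X_1$, and vanishes unless $\theta|h||\xi-\xi'|X_1\le1$. By Schur's test, $\|\mathcal T\|^2\le(\theta|h|)^{-1}$. Hence $K_h$ has operator norm $\lesssim(X\rho)^{-1}(\theta|h|)^{-1/2}$.

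In (11), use this bound for $|h|>\theta^{-1/3}$, and the pointwise bound $|K_h|\lesssim(X\rho)^{-1}$ otherwise. Cauchy–Schwarz gives
$$\|G\|_2^2\lesssim(X\rho)^{-1}\theta^{-1/3}\|f_1\|_2^2\|f_2\|_2^2,$$
which implies (10). ∎

We now prove (8). Let $\ell$ be large and $k\ge\ell$. Let $u_i$ be the average of $1_B$ over cosets of $q^i\mathbb Z_q$. Choose $x\in\mathbb Z_q$ and $t\in q^k\mathbb Z_q$ uniformly, and put $(x_0,x_1,x_2)=(x,x+t,x+\Gamma(t))$. We claim that, for some $c'>0$,
$$\mathbb P(x_0,x_1,x_2\in B)=\mathbb E\,u_{nk+2\ell}(x_0)\,u_{nk+2\ell}(x_1)\,u_{nk+\ell}(x_2)+O(2^{-c'\ell}).\tag{12}$$

Indeed, a $1$-bounded function with mean zero on cosets of $p^{nk+\ell}\mathbb Z_p$ is a sum of $2$-bounded martingale differences, with $\Omega=p^{nk+i}$ for $i>\ell$. The event $|t|=p^{-k-j}$ has probability at most $p^{-j}$. By Lemma 11, replacing $1_B(x_2)$ costs, at the prime $p$,
$$\lesssim\sum_{i>\ell}\sum_{j\ge0}p^{-j}\min(1,p^{(nj-i)/6})\lesssim p^{-\ell/6n}.$$
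Sum over $p$. The other two replacements are then exact, because $x_2\bmod q^{nk+\ell}$ is determined by $x_0,x_1\bmod q^{nk+2\ell}$. This proves (12).

By Lemma 6, there is a positive multiple $k\ll\ell\log(2/\beta)$ of $\ell$ with $\|u_{nk+2\ell}-u_{nk-\ell}\|_1\le\beta/48$. Call a coset of $q^{nk-\ell}\mathbb Z_q$ *regular* if the density $\beta'$ of $B$ on it is at least $\beta/2$, and the mean of $|u_{nk+2\ell}-\beta'|$ on it is at most $\beta'/12$. The union $S$ of the regular cosets has measure at least $\beta/4$. On a regular coset, each of $u_{nk+2\ell}$ and $u_{nk+\ell}$ is at least $\beta/4$ outside a subset of relative measure at most $1/6$.

The event $x_0,x_1,x_2\in S$ is invariant under translating $x$ by $q^{nk-\ell}\mathbb Z_q$. Conditional on it, each $x_i$ is therefore uniform within its coset. So the main term of (12) is at least
$$\tfrac12(\beta/4)^3\,\mathbb P(x_0,x_1,x_2\in S).$$

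By (9), we may replace $\Gamma$ by $\Gamma_0$ in this probability. On a proportion at least $\beta/8$ of the cosets $x_*+q^k\mathbb Z_q$, the set $S$ has density at least $\beta/8$. The map $x\mapsto\phi(x-x_*)$ is a measure-preserving bijection from such a coset to $q^k\mathbb Z_q$. Write $a=v'/v$ with $v,v'\in\mathbb Z$. By (9), every triple $z,\ z+vs,\ z+v's$ with $z,s\in q^k\mathbb Z_q$ pulls back to a triple $x,\ x+t,\ x+\Gamma_0(t)$. Lemma 9(ii) now shows that the main term of (12) is
$$\gg\exp(-\log^{O(1)}(2/\beta)),$$
uniformly in $k,\ell,q$. It dominates the error for a suitable $\ell\ll\log^{O(1)}(2/\beta)$.

Finally, $y\mapsto t=P_1(y)$ is a similarity of $p^\kappa\mathbb Z_p$, of ratio at most $1$, whose image contains $p^k\mathbb Z_p$. Hence $\Lambda^*(1_B,1_B,1_B)\ge q^{-k}\,\mathbb P(x_0,x_1,x_2\in B)$. This proves (8), and with it Theorem 2(b). ∎

## 7. Proof of Theorem 3

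Let $a,b$ be distinct nonzero values among the $P_j'(0)$. By Bézout's identity, we can fix a prime $p\nmid a$ modulo which $0$ is the only common root of the $P_j$.

Put $n_i=p^{2^i}$. For $i\ge1$, Behrend's construction [1] gives $B_i\subseteq\mathbb Z/n_i\mathbb Z$, of density at least $\exp(-O(2^{i/2}))$, in which
$$(b-a)x_0-bx_1+ax_2=0$$
has only constant solutions. Let $B_0=\{0\}\subseteq\mathbb Z/p\mathbb Z$.

Any progression in $[N]$ has $|y|\le C_0N$ for some constant $C_0$. Let $I$ be least with $n_I>C_0N$, so that $2^I\ll\log N$. Averaging over independent random translates $t_i$, we find a set
$$A=\{x\in[N]:x+t_i\bmod n_i\in B_i\text{ for }0\le i\le I\}$$
of size at least
$$N\exp\Big(-O\Big(\sum_{i\le I}2^{i/2}\Big)\Big)\ge N\exp(-O(\sqrt{\log N})).$$

Suppose that $A$ contains a progression with $y\ne0$. The condition modulo $p$ forces $v=v_p(y)\ge1$. Choose $i$ with $v<2^i\le2v$; then $1\le i\le I$. Modulo $n_i$ we have $P_j(y)\equiv P_j'(0)y$ and $ay\not\equiv0$. So the progression gives a nonconstant solution in $B_i$, a contradiction. ∎

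**Remark.** Theorem 1 implies Szemerédi's theorem, so some input of that strength is unavoidable. Take $P_1=y$ and $P_j=jy+y^j$ for $2\le j\le m$. If Szemerédi's theorem failed for length $m+1$, we could take the $B_i$ above to have density $\gg1$ and contain no nonconstant arithmetic progression of that length. The same construction would then give $r_P(N)\ge N(\log N)^{-O(1)}$.
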